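\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tb}{\bar t}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Dimension-free stability of the Brunn--Minkowski inequality\\ in volume radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

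\begin{abstract}
We describe the compact sets $A,B\subset\R^n$ of equal volume for which $|tA+(1-t)B|^{1/n}\le(1+\delta)|A|^{1/n}$, where $\delta$ is a small constant that does not depend on $n$. The sum may then be exponentially larger than the summands. We prove that, up to a factor $1+\eps$ in volume radius, $A$ and $B$ are unions of widely separated translates of one convex body. No convexity or regularity is assumed. For unions of unit cubes in a cube of bounded side, one translate suffices.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $t\in(0,1)$ and $\tb=1-t$. For compact sets $A,B\subset\R^n$ of the same volume, the Brunn--Minkowski inequality reads
$$|tA+\tb B|^{1/n}\ge |A|^{1/n}.$$
The stability problem asks for the structure of $A$ and $B$ when the two sides are close.

In a fixed dimension this problem is now well understood. Christ \cite{Chr} gave a qualitative answer, and Figalli and Jerison \cite{FJ} a quantitative one. Figalli, van Hintum and Tiba \cite{FHT} then obtained the sharp form: if $t\le1/2$ and $|tA+\tb B|\le(1+\eta)|A|$ with $\eta<d_{n,t}$, then some convex set $K$ contains translates of $A$ and $B$ and satisfies
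\begin{equation}\label{eq:FHT}
|K|\le\big(1+c_n\sqrt{\eta/t}\big)|A|.
\end{equation}
A convex body together with a distant point shows that $d_{n,t}$ must be exponentially small in $n$. Van Hintum and Keevash \cite{HK} treated larger sumsets, with bounds on the convex part that depend on $n$. The dependence on the dimension has been studied mostly for convex sets, see e.g.\ \cite{FMP,EK}.

The inequality itself compares volume radii, and high-dimensional geometry usually measures size in the same way. In this normalization, near equality means that
\begin{equation}\label{eq:hyp}
|A|=|B|>0\qquad\text{and}\qquad |tA+\tb B|^{1/n}\le(1+\delta)|A|^{1/n}
\end{equation}
for a small constant $\delta$. This condition is preserved by Cartesian powers, and it allows the volume of the sum to exceed $|A|$ by the factor $(1+\delta)^n$. For \emph{convex} sets and $t=1/2$, the recent proof of Dar's conjecture by Liu, Lu, Sun and Yang \cite{LLSY} shows that \eqref{eq:hyp} implies $|A\cap(B+x)|^{1/n}\ge(1-\sqrt{2\delta})|A|^{1/n}$ for some $x$. For arbitrary sets we know of no earlier stability result in this range. Freiman-type theorems apply, but they lose factors at least $C^n$. At that precision there is no difference between $|A+A|=2^n|A|$ and $|A+A|=3^n|A|$.

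Two examples show what can be expected. The boxes $[0,1+a]^{n/2}\times[0,1]^{n/2}$ and $[0,1]^{n/2}\times[0,1+a]^{n/2}$ satisfy \eqref{eq:hyp} with $\delta=a^2/8$, and their translates overlap in at most a fraction $(1+a)^{-n/2}$ of their volume. So the conclusion must also be stated in volume radius. Next, let $K$ be a convex body and let $P,Q$ be widely spaced finite sets of equal cardinality with $\#(tP+\tb Q)\le(1+\delta)^n\#P$. Then $P+K$ and $Q+K$ satisfy \eqref{eq:hyp}. For $t=1/2$ and large $n$, we may take $P=Q$ to be an arbitrarily long arithmetic progression. So a single convex set cannot suffice.

Our main result says that every solution of \eqref{eq:hyp} resembles the second example.

\begin{thm}\label{main}
For all $t,\eps\in(0,1)$ there is $\delta>0$ such that the following holds in every dimension $n$. If compact sets $A,B\subset\R^n$ satisfy \eqref{eq:hyp}, then there are a convex body $K$ and finite sets $P,Q\subset\R^n$ such that
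\begin{enumerate}[(i)]
\item the sets $p+\eps^{-1}K$, $p\in P$, are pairwise disjoint, and so are the sets $q+\eps^{-1}K$, $q\in Q$;
\item $|P+K|^{1/n}$ and $|Q+K|^{1/n}$ are at most $(1+\eps)|A|^{1/n}$;
\item $|A\cap(P+K)|^{1/n}$ and $|B\cap(Q+K)|^{1/n}$ are at least $(1-\eps)|A|^{1/n}$;
\item $tP+\tb Q$ is covered by at most $(1+\eps)^n\min\{\#P,\#Q\}$ translates of $K-K$.
\end{enumerate}
\end{thm}

For sets of bounded resolution the arithmetic part disappears, and we obtain a single convex set, as in \eqref{eq:FHT}.

\begin{thm}\label{cubes}
For all $t,\eps\in(0,1)$ and $M\ge1$ there is $\delta>0$ such that the following holds in every dimension $n$. If compact sets $A,B\subset[0,M]^n$ are unions of translates of $[0,1]^n$ and satisfy \eqref{eq:hyp}, then there are a convex body $K$ and points $p,q$ with
$$|K|\le(1+\eps)^n|A|\qquad\text{and}\qquad |A\cap(p+K)|,\ |B\cap(q+K)|\ge(1-\eps)^n|A|.$$
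\end{thm}

Both theorems rest on a local statement: at every scale, and around a typical point, $A$ is almost log-concave. Here $\cW$ is the quadratic Wasserstein distance.

\begin{thm}\label{local}
For all $t,\eps\in(0,1)$ there is $\delta>0$ such that the following holds in every dimension $n$. Suppose that compact sets $A,B\subset\R^n$ satisfy \eqref{eq:hyp}. Let $X$ be uniform on $A$ and let $G$ be an independent standard Gaussian vector. Then for every $R>0$,
$$\EE\inf_{\nu\ \text{log-concave}}\cW^2\Big(\operatorname{Law}\big(X\,\big|\,X+\sqrt R\,G\big),\nu\Big)\le\eps Rn .$$
\end{thm}

These results are qualitative: we obtain no explicit dependence of $\delta$ on $\eps$ and $t$. In a fixed dimension they say less than \eqref{eq:FHT}. Their content is the uniformity in $n$.

\subsection{Notation and conventions}

We write $|\cdot|$ for Lebesgue measure, the Euclidean norm and the Hilbert--Schmidt norm, and $\|Z\|=(\EE|Z|^2)^{1/2}$. Differential entropy, mutual information and relative entropy are denoted by $H$, $I$ and $D$. The Fisher information matrix of $U$ is $J(U)$. The letters $G,G',\dots$ denote standard Gaussian vectors, independent of everything introduced before them, and $\phi_s$ is the density of $\sqrt sG$. Orthogonal projections are denoted by $\Pi$. The negative part of a symmetric matrix $S$ is $S_-\ge0$. Constants $C$ depend only on $t$ unless we say otherwise. Optimal couplings that depend on a parameter are chosen measurably.

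\subsection{Overview of the proofs of the main results}

We call the law of $X$ given $X+\sqrt sG$ a \emph{window} of $A$. This is Eldan's stochastic localization \cite{El}. It was used by Eldan, Lehec and Shenfeld \cite{ELS} and by Eldan and Mikulincer \cite{EM} to study the stability of inequalities with Gaussian extremizers. Here every convex body is an extremizer, so there is no fixed model to compare with.

The hypothesis pairs typical windows of $A$ with almost identical windows of $B$. It follows that the smoothed density of $A$ has an almost Lipschitz score, and that at typical points it is log-concave in all but $o(n)$ directions. Theorem \ref{local} turns this local convexity into global convexity, in the spirit of the Tietze--Nakajima theorem. We enlarge the windows in small steps. Each step loses a little convexity. A gap phenomenon, proved by adapting the transport argument of Cordero-Erausquin \cite{CE}, then recovers it.

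Next we choose the shape of the windows. We find a Gaussian that can be added to $X$ at small entropy cost and that is critical in every direction. It plays the role of Milman's ellipsoid \cite{Mi,BBP}, but with cost $\eps n$ in place of $Cn$. The danger is very fine structure whose direction varies over $A$. We exclude it by moving along a great circle in Gaussian space and applying a triangle inequality of Ruzsa type. The combination of Gaussian rotation and transport is reminiscent of Rioul's proof of the entropy power inequality \cite{Ri}. We also use the gap between the first two Hermite degrees, as in proofs of entropy growth \cite{ABBN}. The resulting division of scales into saturated and sparse ones is analogous to Hochman's inverse theorem in fixed dimension \cite{Ho}.

Finally, we show that windows much larger than the critical scale see isolated pieces of $A$, and that these pieces are close to translates of one another.

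\subsection{Structure of the paper}

Section \ref{s:red} states the two propositions to which Theorems \ref{main} and \ref{cubes} reduce. Sections \ref{s:I} and \ref{s:local} prove Theorem \ref{local}. Sections \ref{s:II} and \ref{s:III} use it to prove the two propositions, and Section \ref{s:final} concludes. The bound \eqref{eq:FHT} is used only to dispose of bounded dimensions.

\section{Initial reductions}\label{s:red}

\subsection{Setup}

\begin{defn}
A \emph{tight sequence} is a sequence of pairs of compact sets $A,B\subset\R^n$ with $|A|=|B|=V>0$ and $|tA+\tb B|\le e^{\delta n}V$, where $\delta\to0$. The number $t$ is fixed, while $n$, $V$ and $\delta$ vary.
\end{defn}

We always work with a tight sequence and suppress its index. The symbol $o(n)$ denotes $n$ times a quantity tending to zero along the sequence, with all other parameters fixed; similarly for $o(\sqrt n)$. Such estimates are uniform over the couplings and projections that occur in them. Tightness is preserved by applying an invertible linear map to both sets, and by exchanging $(A,t)$ with $(B,\tb)$. Hence every statement about $A$ has a counterpart for $B$.

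Let $X,Y$ be uniform on $A,B$, and let $X_s,Y_s$ be Brownian motions started at $X,Y$. Let $f,g,h$ be $1/V$ times the indicators of $A$, $B$ and $tA+\tb B$. Put $f_s=f*\phi_s$, define $g_s,h_s$ in the same way, and put $u_s=-\log f_s$. Let $\mu_{s,x}$ be the law of $X-x$ given $X_s=x$, and let $\mu'_{s,y}$ be the law of $Y-y$ given $Y_s=y$. Finally, set $\Gamma_s=sJ(X_s)$ and $\Gamma_s'=sJ(Y_s)$.

We use the following standard facts.

\smallskip\noindent\emph{Gaussian channels.} If $a\sim\mu_{s,x}$, then $\nabla u_s(x)=-\EE a/s$ and $\nabla^2u_s(x)=\Id/s-\Cov(a)/s^2$. We have $\Gamma_s=\Cov(\EE[G\mid X+\sqrt sG])\le\Id$, and
\begin{equation}\label{eq:mmse}
\frac{d}{ds}H(X\mid X_s)=\frac{n-\tr\Gamma_s}{2s}=\frac{\|X-\EE[X\mid X_s]\|^2}{2s^2}.
\end{equation}
The last numerator is nondecreasing in $s$. The matrix $J(U)$ is at least $\Cov(U)^{-1}$, and it decreases when independent noise is added. If $G_\Sigma\sim N(0,\Sigma)$, then the derivative of $\Sigma\mapsto H(U+G_\Sigma)$ in the direction $e\otimes e$ is $\frac12\ip{J(U+G_\Sigma)e}{e}$. We often use $H(U)\le\frac n2\log(2\pi e\|U\|^2/n)$.

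\smallskip\noindent\emph{Transport} \cite{Mc,Vi}. Let $U$ and $T(U)$ have finite entropies and second moments, where $T$ is the gradient of a convex function. Then $\EE\log\det\nabla T(U)=H(T(U))-H(U)$, where $\nabla T$ is the absolutely continuous part of the derivative. For two such maps, concavity of $\log\det$ gives
\begin{equation}\label{eq:mccann}
H\big(tT_1(U)+\tb T_2(U)\big)\ge tH(T_1(U))+\tb H(T_2(U)).
\end{equation}
In particular this holds for the Brenier coupling of two laws.

\smallskip\noindent\emph{Log-concave measures.} If $\nu$ is log-concave and $\nu*\phi_s=e^{-\psi}$, then $0\le\nabla^2\psi\le\Id/s$. Under $e^{-\psi}$ we have $\Var\psi\le n$ \cite{FMW}.

\smallskip\noindent\emph{Gaussian inequalities.} Besides the Poincar\'e inequality, we use Bessel's inequality $|\EE[F(G)\otimes G]|\le\|F(G)\|$ for vector-valued $F$. For scalar $F$ we use the Maurey--Pisier inequality $\EE e^{F-\EE F}\le\EE e^{\pi^2|\nabla F|^2/8}$ \cite{Pi}. We also use Talagrand's inequality on Wiener space \cite{FU}: a law of relative entropy $D$ is the law of $\beta+k$, where $\beta$ is a Brownian motion and $\EE\int|\dot k|^2\le2D$.

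\begin{defn}
A tight sequence is \emph{$\eps$-regular} if $n\to\infty$ and
\begin{enumerate}[(R1)]
\item $H(X_1)-H(X)\le\eps n$ and $H(Y_1)-H(Y)\le\eps n$;
\item for every integer $R\ge1$ the limit
$$\lambda(R)=\lim\frac1n\big[H(X\mid X_R)-H(X\mid X_1)+H(Y\mid Y_R)-H(Y\mid Y_1)\big]$$
exists, and the nondecreasing function $\lambda$ is bounded.
\end{enumerate}
\end{defn}

\subsection{Propositions}

\begin{prop}\label{position}
Let $\eps>0$. Every tight sequence with $n\to\infty$ has a subsequence that becomes $\eps$-regular after a linear map is applied to each pair.
\end{prop}

\begin{prop}\label{extract}
For every $\eps$-regular sequence, $0<\eps<1$, there is $R$ with the following property. For every $L>4\sqrt R$ and all sufficiently late terms, there are a convex body $K\subset\{|x|\le2\sqrt{Rn}\}$ and finite $L\sqrt n$-separated sets $P,Q$ such that
$$|A\cap(p+K)|\ge e^{-C\eps n}|K|\quad\text{for all }p\in P,\qquad |A\cap(P+K)|\ge e^{-C\eps n}V,$$
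and the same holds for $B$ and $Q$.
\end{prop}

\section{Intermediate results, Part I: matched windows}\label{s:I}

\subsection{Setup}

Define
$$\cE_s(x,y)=\log h_s(tx+\tb y)-t\log f_s(x)-\tb\log g_s(y),\qquad \cE_s(x)=\inf_y\cE_s(x,y).$$

\subsection{Lemmas}

\begin{lem}\label{match}
We have $\cW^2(\mu_{s,x},\mu'_{s,y})\le Cs\,\cE_s(x,y)$; in particular $\cE_s\ge0$. For every coupling of $X_s$ and $Y_s$,
$$\EE\,\cE_s(X_s,Y_s)\le\delta n+tH(X_s)+\tb H(Y_s)-H(tX_s+\tb Y_s).$$
For the Brenier coupling the right side is at most $\delta n$. Hence $\EE\,\cE_s(X_s)\le\delta n$.
\end{lem}

\begin{lem}\label{score}
For fixed $s>0$ the following hold.
\begin{enumerate}[(a)]
\item $|\nabla u_s(x')-\nabla u_s(x)|\le C|x'-x|/s+C\sqrt{\cE_s(x)/s}$ for all $x,x'$.
\item $\EE\tr\big(\nabla^2u_s(X_s)\big)_-=o(n)$.
\item There is a $(C/s)$-Lipschitz map $\Phi_s\colon\R^n\to\R^n$ with $\|\Phi_s(X_s)-\nabla u_s(X_s)\|=o(\sqrt n)$.
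\end{enumerate}
\end{lem}

\begin{lem}\label{transport}
Fix $s>0$ and $0<r\le1$, and let $\pi_w$ be the law of $X_s$ given $X_{s+r}=w$. There is a function $\eta$ with $\|\eta(X_{s+r})\|=o(\sqrt n)$ such that, for all $w$ and all probability measures $\nu$,
$$\cW(\nu,\pi_w)\le C_{s,t}\sqrt{D(\nu\|\pi_w)}+\eta(w).$$
\end{lem}

\subsection{Proofs of Lemmas}

\begin{proof}[Proof of Lemma \ref{match}]
Put $z=tx+\tb y$, and let $\omega(c)=h(z+c)\phi_s(c)/h_s(z)$, a probability density. The density of $\mu_{s,x}$ is $f(x+a)\phi_s(a)/f_s(x)$, and similarly for $\mu'_{s,y}$. Where both are positive,
$$\log\omega(ta+\tb b)= t\log\mu_{s,x}(a)+\tb\log\mu'_{s,y}(b)-\cE_s(x,y)+\frac{t\tb}{2s}|a-b|^2 .$$
Integrate this against the Brenier coupling. The left side has mean at most $-H(ta+\tb b)$, so \eqref{eq:mccann} gives the first claim. For the second, put $S=tX_s+\tb Y_s$ and use $\EE\log h_s(S)\le\log\int h_s-H(S)\le\delta n-H(S)$.
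\end{proof}

\begin{proof}[Proof of Lemma \ref{score}]
By scaling, assume $s=1$. Fix $x,y$, write $\cE=\cE_1(x,y)$, and let $a\sim\mu_{1,x}$ and $b\sim\mu'_{1,y}$. Let $\Lambda(v)=\log\EE e^{\ip{v}{a-\EE a}}$, and define $\Lambda'$ from $b$ in the same way. Then
$$u_1(x+v)=u_1(x)+|v|^2/2-\ip{v}{\EE a}-\Lambda(v).$$
So the inequality $\cE_1(x+v/t,\,y-v/\tb)\ge0$ becomes
\begin{equation}\label{eq:laplace}
t\Lambda(v/t)+\tb\Lambda'(-v/\tb)\le\frac{|v|^2}{2t\tb}+\cE+\ip{v}{\EE b-\EE a}.
\end{equation}
By Lemma \ref{match}, $|\EE a-\EE b|\le C\sqrt\cE$. Thus the nonnegative convex functions $\Lambda,\Lambda'$ are at most $C(|v|^2+\cE)$, and their gradients are at most $C(|v|+\sqrt\cE)$. This proves (a).

For (b), take $v=\sqrt\beta\,\Pi G$ with $0<\beta\le1/C$, and let $F(G)=\Lambda(v/t)$. Then $|\nabla F|^2\le C\beta(\beta|G|^2+\cE)$. By Jensen's inequality,
$$\EE e^F=\EE\exp\Big(\frac{\beta}{2t^2}|\Pi(a-\EE a)|^2\Big)\ge\exp\Big(\frac{\beta}{2t^2}\tr\Pi\Cov a\Big).$$
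The Maurey--Pisier inequality now gives $\EE F\ge\frac{\beta}{2t^2}\tr\Pi\Cov a-C\beta^2n-C\beta\cE$. Argue in the same way for $\Lambda'$, average \eqref{eq:laplace} over $G$, and optimize $\beta$. This yields
$$\frac1t\tr\Pi(\Cov a-\Id)+\frac1{\tb}\tr\Pi(\Cov b-\Id)\le C(\cE+\sqrt{n\cE}).$$
By Lemma \ref{match}, the square roots of $\tr\Pi\Cov a$ and $\tr\Pi\Cov b$ differ by at most $C\sqrt\cE$. Both traces are at most $C(n+\cE)$. Hence $\tr\Pi(\Cov a-\Id)\le C(\cE+\sqrt{n\cE})$. Maximize over $\Pi$, minimize over $y$, and average over $x$.

For (c), put $\varrho=\sqrt{\cE_1(\cdot)}$. Take a maximal set $N$ in which distinct points satisfy $|x-x'|\ge\min\{\varrho(x),\varrho(x')\}$. By (a), $\nabla u_1$ is $C$-Lipschitz on $N$. Extend it to $\Phi_1$ by Kirszbraun's theorem. By maximality every $x$ is within $\varrho(x)$ of $N$. So (a) gives $|\Phi_1(x)-\nabla u_1(x)|\le C\varrho(x)$.
\end{proof}

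\begin{proof}[Proof of Lemma \ref{transport}]
We follow the method of Djellout, Guillin and Wu \cite{DGW}. Given $X_{s+r}=w$, the reversed process $\xi_\tau=X_{s+r-\tau}$, $0\le\tau\le r$, solves
$$d\xi_\tau=-\nabla u_{s+r-\tau}(\xi_\tau)\,d\tau+d\beta_\tau,\qquad\xi_0=w .$$
Since $A$ is bounded, the drift is Lipschitz, and $\xi_r=\Xi(\beta)$ is a function of the driving path. Lemma \ref{score}(a), applied at the points $\xi_\tau$, and Gronwall's inequality give
$$|\Xi(\beta+k)-\Xi(\beta)|^2\le C_{s,t}\int_0^r\big(|\dot k_\tau|^2+\cE_{s+r-\tau}(\xi_\tau)\big)\,d\tau .$$
Apply Talagrand's inequality to the law with density $(d\nu/d\pi_w)\circ\Xi$ with respect to Wiener measure. This proves the lemma with $\eta(w)^2=C_{s,t}\,\EE_w\int_0^r\cE_{s+r-\tau}(\xi_\tau)\,d\tau$, whose mean is at most $C_{s,t}\delta n$.
\end{proof}

\section{Proof of the local theorem (Theorem \ref{local})}\label{s:local}

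\subsection{Setup}

Fix $s\in(0,1)$. In this section constants may depend on $s$. Let $0<r\le1-s$. A triple $(U,U',W)$ is \emph{$r$-admissible} if both $(U,W)$ and $(U',W)$ have the law of $(X_s,X_{s+r})$. For such a triple put $\Theta=\nabla u_s(U)$. Since $\|U-W\|=\|U'-W\|$, we have $\|U'-U\|\le2\sqrt n$ and
\begin{equation}\label{eq:polar}
\EE\ip{U-W}{U'-U}=-\tfrac12\|U'-U\|^2 .
\end{equation}
Define
$$M_r(b)=\sup\Big\{\EE\ip{\Theta}{U'-U}-\frac b2\|U'-U\|^2\Big\}\ge0,$$
where the supremum is over all $r$-admissible triples. This measures the failure of $u_s+b|x|^2/2$ to be convex on a typical window.

If $U$ and $U'$ both have the law of $X_s$, then $\EE[u_s(U')-u_s(U)]=0$. Integrating Lemma \ref{score}(a) along the segment from $U$ to $U'$ therefore gives
\begin{equation}\label{eq:semi}
\EE\ip{\nabla u_s(U)}{U'-U}\le C\|U'-U\|^2+o(n).
\end{equation}

\subsection{Propositions}

\begin{prop}\label{gap}
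If $M_r(b_0)=o(n)$ for some $0<b_0<1/r$, then $M_r(b)=o(n)$ for every $b>0$.
\end{prop}

\begin{prop}\label{step}
For every $r_0>0$ there is $q_0>0$ such that the following holds. Suppose $r_0\le r<r'\le1-s$ and $1-r/r'\le q_0$. If $M_r(b)=o(n)$ for every $b>0$, then $M_{r'}(1/2)=o(n)$.
\end{prop}

\subsection{Proof of Theorem \ref{local}}

By scaling, it suffices to take $R=1$ and to show that the expectation in the theorem is $o(n)$ along every tight sequence.

By \eqref{eq:semi}, the hypothesis of Proposition \ref{gap} holds for some small $r_0$. Applying Propositions \ref{gap} and \ref{step} alternately, a fixed number of times, we get $M_r(1/2)=o(n)$ for $r=1-s$.

Condition on $W=w$, so that $U\sim\pi_w$, and put $Z=\Theta+\frac12(U-w)$. Let $m(w)$ be the supremum of $\EE\ip{Z}{U'-U}$ over all couplings with $U'\sim\pi_w$. By \eqref{eq:polar}, $\EE\,m(W)=M_r(1/2)$. Kantorovich duality provides a convex function $\chi$ with
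$$\EE\big[\chi(U)+\chi^*(Z)-\ip ZU\big]=m(w).$$
It is finite everywhere, since $\pi_w$ has full support. Put $\kappa=1/r-1/2\ge1/2$ and $\psi=\chi+\kappa|x-w|^2/2$. Let $\nu$ be the log-concave probability measure proportional to $e^{-\psi}$, and let $T$ be the Brenier map from $\pi_w$ to $\nu$.

The gradient of $-\log\pi_w$ at $U$ is $Z+\kappa(U-w)$. We use $\log\det\nabla T\le\tr\nabla T-n$, integration by parts, and $\ip Z{T(U)}\le\chi(T(U))+\chi^*(Z)$. This gives
\begin{align*}
H(\nu)-H(\pi_w)&\le\EE\ip{Z+\kappa(U-w)}{T(U)-U}\\
&\le\int\psi\,d\nu-\int\psi\,d\pi_w+m(w)-\frac\kappa2\cW^2(\pi_w,\nu).
\end{align*}
The measure $\nu$ maximizes entropy minus the mean of $\psi$. Hence $\cW^2(\pi_w,\nu)\le4m(w)$.

Finally, the laws of $X$ and $X_s$ given $X_1$ are at mean square distance at most $sn$. So the expectation in the theorem is at most $2sn+o(n)$, and $s$ was arbitrary. \qed

\subsection{Proofs of Propositions}

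\begin{proof}[Proof of Proposition \ref{gap}]
Fix $b,\eps>0$. We construct an $r$-admissible triple such that
\begin{align}
\EE\ip{\Theta}{U'-U}-\frac b2\|U'-U\|^2&\ge M_r(b)-\eps n-o(n),\label{eq:g1}\\
\EE\ip{\Theta}{U'-U}-\frac1{2r}\|U'-U\|^2&\ge-\eps n-o(n).\label{eq:g2}
\end{align}
This suffices. Indeed, \eqref{eq:g2} and the hypothesis give $(1/r-b_0)\|U'-U\|^2\le2\eps n+o(n)$. Then \eqref{eq:g1} and the hypothesis give $M_r(b)\le\eps n+\frac{b_0}2\|U'-U\|^2+o(n)$, and $\eps$ is arbitrary.

Choose parameters $\eps\gg\alpha\gg\tau\gg\rho$, each small in terms of the preceding ones and of $t,s,r,b$. Constants may now also depend on $r$ and $b$. Let $U=X_s$ and $W=X_{s+r}$.

\smallskip\noindent\emph{Step 1: a smooth version of the score.} Put $s'=s+\alpha^2$ and $\bar\Phi(x)=\EE\Phi_{s'}(x+\alpha G)$. Since $\nabla u_{s'}(X_{s'})=\EE[\Theta\mid X_{s'}]$, we have
$$\|\Theta-\nabla u_{s'}(X_{s'})\|\le\|\Theta-\Phi_s(X_{s'})\|\le C\alpha\sqrt n+o(\sqrt n).$$
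Replacing $\nabla u_{s'}$ by $\Phi_{s'}$ and conditioning on $U$, we obtain
\begin{equation}\label{eq:close}
\|\Theta-\bar\Phi(U)\|\le C\alpha\sqrt n+o(\sqrt n).
\end{equation}
The matrix $\nabla\bar\Phi(x)=\alpha^{-1}\EE[\Phi_{s'}(x+\alpha G)\otimes G]$ has operator norm at most $C$. By Bessel's inequality it is a $(C/\alpha)$-Lipschitz function of $x$ in the Hilbert--Schmidt norm.

Let $S(x)$ be $b\,\Id$ plus the positive part of the symmetric part of $\nabla\bar\Phi(x)$. Taking this positive part is the projection onto a convex cone, so $S$ is also $(C/\alpha)$-Lipschitz. We claim that
\begin{equation}\label{eq:psd}
\|\nabla\bar\Phi(U)+b\,\Id-S(U)\|=o(\sqrt n).
\end{equation}
To see this, let $E=\EE[\nabla^2u_{s'}(X_{s'})\mid U]$. Gaussian integration by parts, Bessel's inequality and Lemma \ref{score}(c) give $\|\nabla\bar\Phi(U)-E\|=o(\sqrt n)$. The matrix $E$ is symmetric, and $\EE\tr E_-=o(n)$ by Lemma \ref{score}(b) and convexity. So the antisymmetric part of $\nabla\bar\Phi(U)$ has norm $o(\sqrt n)$, and the negative part of its symmetric part has mean trace $o(n)$. That negative part has bounded operator norm, and \eqref{eq:psd} follows.

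\smallskip\noindent\emph{Step 2: the triple.} Put
$$Z_0=\bar\Phi(U)+b(U-W),\qquad Z=Z_0+\rho G .$$
Let $T_w$ be the Brenier map from the law of $Z$ given $W=w$ to $\pi_w$, and put $U'=T_W(Z)$. This triple is admissible, and it maximizes $\EE\ip Z{U'-U}$ among admissible choices of $U'$. By \eqref{eq:polar} and \eqref{eq:close}, this functional differs from the one defining $M_r(b)$ by at most $C(\alpha+\rho)n+o(n)$. This proves \eqref{eq:g1}.

\smallskip\noindent\emph{Step 3: the entropy of $Z$.} We show that
\begin{equation}\label{eq:HZ}
H(Z\mid W)\le H(U\mid W)+\EE\log\det S(U)+\eps n+o(n).
\end{equation}
Let $\xi=X_{s-\tau^2}$, so that $U=\xi+\tau G'$ with $G'$ independent of $\xi$. By the Poincar\'e inequality, the mean conditional variance of $\bar\Phi(U)-\tau\nabla\bar\Phi(\xi)G'$ given $\xi$ is at most $C\tau^4n/\alpha^2$. Together with \eqref{eq:psd} and $S\ge b\,\Id$, this gives
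$$Z=z(\xi,W)+\tau S(\xi)(G'+e),\qquad\|e\|\le C(\tau/\alpha+\rho/\tau)\sqrt n+o(\sqrt n),$$
for some function $z$. Therefore
$$H(Z\mid\xi,W)\le\frac n2\log(2\pi e\tau^2)+\EE\log\det S(\xi)+\sqrt n\,\|e\| .$$
Given $(\xi,W)$, the vector $U$ is Gaussian with covariance $\frac{\tau^2r}{r+\tau^2}\Id$. So
$$I(Z;\xi\mid W)\le I(U;\xi\mid W)\le H(U\mid W)-\frac n2\log(2\pi e\tau^2)+C\tau^2n .$$
Add these bounds. Since $\EE|\log\det S(\xi)-\log\det S(U)|\le C\tau n/\alpha$, we get \eqref{eq:HZ}.

\smallskip\noindent\emph{Step 4: integration by parts.} Let $\bar T_w=T_w*\phi_{\rho^2}$ and $N=\nabla\bar T_W(Z_0)$. The matrix $N$ is symmetric and nonnegative. Since $N=\rho^{-1}\EE[(U'-W)\otimes G\mid U,W]$, we have $\|N\|\le\sqrt n/\rho$. Also $N\ge\EE[\nabla T_W(Z)\mid U,W]$, so concavity of $\log\det$ gives
$$\EE\log\det N\ge H(U\mid W)-H(Z\mid W).$$
By \eqref{eq:polar}, the left side of \eqref{eq:g2} equals $\EE\ip{\Theta+(U-W)/r}{\bar T_W(Z_0)-U}$. The first factor is $-\nabla\log\pi_W(U)$. Integrating by parts and using \eqref{eq:psd}, we find that it equals
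\begin{align*}
\EE\tr\big(N(\nabla\bar\Phi(U)+b\,\Id)\big)-n&=\EE\tr(NS(U))-n+o(n)\\
&\ge\EE\log\det N+\EE\log\det S(U)-o(n).
\end{align*}
Now \eqref{eq:HZ} gives \eqref{eq:g2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Let $(U,U',W)$ be $r'$-admissible, and put $d=\|U'-U\|$ and $q=1-r/r'$. The point
$$\tilde W=qU+(1-q)W+\sqrt{qr}\,G$$
lies on a Brownian bridge from $U$ to $W$, so $(U,\tilde W)$ has the law of $(X_s,X_{s+r})$. The pair $(U',\tilde W+q(U'-U))$ has this law too. By data processing, the law of $(U',\tilde W)$ has relative entropy at most $qd^2/(2r)$ with respect to it.

Apply Lemma \ref{transport} conditionally on $\tilde W$. We obtain $U''$ such that $(U,U'',\tilde W)$ is $r$-admissible and
$$\|U''-U'\|\le\kappa d+o(\sqrt n),\qquad\kappa=C\sqrt{q/r_0}.$$
We may assume $\kappa\le1$. With $\Theta''=\nabla u_s(U'')$, write
$$\EE\ip{\Theta}{U'-U}=\EE\ip{\Theta}{U''-U}+\EE\ip{\Theta-\Theta''}{U'-U''}+\EE\ip{\Theta''}{U'-U''}.$$
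Bound the three terms by the hypothesis, by Lemma \ref{score}(c) and by \eqref{eq:semi}, respectively. The total is at most $(2b+C\kappa)d^2+o(n)$. For $b=1/16$ and small $q_0$ this is at most $d^2/4+o(n)$.
\end{proof}

\section{Intermediate results, Part II: the critical scale}\label{s:II}

\subsection{Setup}

Take $X$ and $Y$ independent. For a positive definite matrix $\Sigma$, let $G_\Sigma\sim N(0,\Sigma)$, and consider the two observations
$$O_1=tX+G_\Sigma,\qquad O_2=-\tb Y+G_\Sigma$$
of the same Gaussian vector. Put $J_i(\Sigma)=J(O_i)$ and
$$F_i(\Sigma)=I(G_\Sigma;O_i),\qquad\dd(\Sigma)=I(G_\Sigma;O_2\mid O_1)+I(G_\Sigma;O_1\mid O_2).$$
Thus $F_1=H(tX+G_\Sigma)-H(tX)$ is the entropy cost of smoothing, and similarly for $F_2$. The $F_i$ are increasing and tend to $0$ with $\Sigma$, and $\dd\le F_1+F_2$. Moreover,
$$I(G_\Sigma;O_2\mid O_1)=H(O_1-O_2\mid O_1)-H(\tb Y)\le H(tX+\tb Y)-H(\tb Y).$$
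Together with the symmetric bound this gives $\dd\le Cn$ for all $\Sigma$, once $\delta\le1$. Define
$$\Psi(\Sigma)=16\,\dd(\Sigma)-4\sum_{i=1}^2\big(F_i(\Sigma)-F_i(\Sigma/2)\big)\le16\,\dd(\Sigma).$$
The quantities $F_i$, $\dd$ and $\Psi$ are unchanged by a simultaneous linear change of variables.

\subsection{Lemmas}

\begin{lem}\label{hermite}
The derivative of $\Psi$ in the direction $e\otimes e$ is at least $\sum_i\ip{(J_i-J_i\Sigma J_i)e}{e}$. In particular $\Psi\ge0$, and
\begin{equation}\label{eq:polarize}
\int_0^\infty\big[\tr(\Gamma_s-\Gamma_s^2)+\tr(\Gamma'_s-\Gamma_s'^2)\big]\frac{ds}s\le Cn .
\end{equation}
\end{lem}

\begin{lem}\label{chain}
Let $\gamma$ be small in terms of $t$. If $\delta\le\gamma$ and $\tr\Sigma(J_1+J_2)\le\gamma n$, then $\dd(\Sigma)\le C\gamma^{1/4}n$.
\end{lem}

\begin{lem}\label{monotone}
For fixed $0<\sigma\le s$ we have $\tr\Pi\Gamma_s\ge\tr\Pi\Gamma_\sigma-o(n)$ and $\tr\Pi\Gamma_s=\tr\Pi\Gamma_s'+o(n)$.
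\end{lem}

\subsection{Proof of Proposition \ref{position}}

Fix a small $\gamma<1/2$ and discard the terms with $\delta>\gamma$. For each pair, choose $\sigma_0>0$ with $(F_1+F_2)(\sigma_0\Id)\le\gamma/2$. Let
$$\mathcal S=\{\Sigma\ge\sigma_0\Id:\ J_1(\Sigma)+J_2(\Sigma)\le\gamma\Sigma^{-1}\}.$$
Concavity of $\sigma\mapsto F_i(\sigma\Id)$ gives $\sigma_0\tr J_i\le2F_i$ at $\sigma_0\Id$, so $\sigma_0\Id\in\mathcal S$. The set $\mathcal S$ is compact, because $J_1\ge(\Cov(tX)+\Sigma)^{-1}$. Let $\Sigma$ maximize $\Psi-F_1-F_2$ on $\mathcal S$, and change variables so that $\Sigma=\Id$.

We claim that $J_1+J_2=\gamma\,\Id$. Otherwise $J_1+J_2$ has a unit eigenvector $e$ with eigenvalue less than $\gamma$. Adding noise decreases the $J_i$, so a small positive multiple of $e\otimes e$ can be added to $\Sigma$ without leaving $\mathcal S$. By Lemma \ref{hermite}, the derivative of $\Psi-F_1-F_2$ in this direction is at least $(\frac12-\gamma)\ip{(J_1+J_2)e}{e}>0$. This contradicts maximality.

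Comparing the maximum with the value at the starting point, and using Lemma \ref{chain}, we get
$$F_1+F_2\le\Psi+\gamma/2\le C\gamma^{1/4}n.$$
Since $H(X_1)-H(X)\le F_1$ and $H(Y_1)-H(Y)\le F_2$, this proves (R1) for small $\gamma$.

The claim says that $\Gamma_{1/t^2}+\Gamma'_{1/\tb^2}=\gamma\,\Id$. Let $s_0=\max\{t^{-2},\tb^{-2}\}$ and fix $s\ge s_0$. By Lemma \ref{monotone}, $\tr\Pi\Gamma_s\ge\frac\gamma2\tr\Pi-o(n)$ for all $\Pi$. So all but $o(n)$ eigenvalues of $\Gamma_s$ are at least $\gamma/4$, and
$$n-\tr\Gamma_s\le\frac4\gamma\tr(\Gamma_s-\Gamma_s^2)+o(n).$$
Now \eqref{eq:mmse}, \eqref{eq:polarize} and dominated convergence give
$$H(X\mid X_R)-H(X\mid X_1)\le Cn/\gamma+o(n)$$
for each fixed $R$, with $C$ independent of $R$. The same holds for $Y$. A diagonal subsequence satisfies (R2). \qed

\subsection{Proofs of Lemmas}

\begin{proof}[Proof of Lemma \ref{hermite}]
We may take $\Sigma=\Id$ and $G_\Sigma=G$. Write $\partial$ for the derivative in the direction $e\otimes e$. Put
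$$\rho_i=\EE[\ip Ge\mid O_i],\qquad\rho_*=\EE[\ip Ge\mid O_1,O_2],\qquad v_i=\EE\Var(\rho_i\mid G).$$
Then $\partial F_i=\frac12\|\rho_i\|^2$. The same formula, applied conditionally on $O_1-O_2$, gives $\partial I(G;O_1,O_2)=\frac12\|\rho_*\|^2$. The observations are independent given $G$, so
\begin{equation}\label{eq:dd}
\partial\dd=\tfrac12\big(\|\rho_*-\rho_1\|^2+\|\rho_*-\rho_2\|^2\big)\ge\tfrac14\|\rho_1-\rho_2\|^2\ge\tfrac14(v_1+v_2).
\end{equation}

Take $i=1$ and drop the index. Write $G=G_1+G_2$, with independent summands of covariance $\Id/2$. Put
$$\rho'=\EE[2\ip{G_1}e\mid tX+G_1],\qquad j=\|\rho\|^2=\ip{Je}e,\qquad j'=\|\rho'\|^2=\ip{J(\Id/2)e}e.$$
Since $\rho=\EE[\rho'\mid O]$, we have
$$j=\EE\big[\rho'\,\EE[\rho\mid X,G_1]\big]\le\tfrac14j'+\big\|\EE[\rho\mid X,G_1]\big\|^2 .$$
Let $\bar\rho=\EE[\rho\mid G]$. The variables $\EE[\bar\rho\mid G_1]$ and $\EE[\rho-\bar\rho\mid X,G_1]$ are orthogonal, and the second has squared norm at most $v$. The function $\bar\rho$ has mean zero, and its linear part is $\ip{Je}G$. Conditioning on $G_1$ multiplies the squared norm of its Hermite component of degree $k$ by $2^{-k}$. Hence $\|\EE[\bar\rho\mid G_1]\|^2\le\frac14(j+|Je|^2)$. Altogether,
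$$(j-|Je|^2)+(2j-j')\le4v .$$
Here $2j-j'=4\,\partial(F(\Sigma)-F(\Sigma/2))$. Summing over $i$ and using \eqref{eq:dd} proves the first claim.

Since $J_i\le\Sigma^{-1}$, the function $\Psi$ is increasing, and it tends to $0$ with $\Sigma$. Integrate along $\Sigma=s\,\Id$, noting that $sJ_1=\Gamma_{s/t^2}$ and $sJ_2=\Gamma'_{s/\tb^2}$. The bound $\Psi\le Cn$ gives \eqref{eq:polarize}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{chain}]
Take $\Sigma=\Id$. Given laws $\alpha,\alpha'$, form $O=\xi+G$ and $O'=\xi'+G$ with independent $\xi\sim\alpha$ and $\xi'\sim\alpha'$, and set
$$\Delta(\alpha,\alpha')=I(G;O'\mid O)+I(G;O\mid O').$$
The function $\Delta$ satisfies the triangle inequality. Indeed, for three observations that are independent given $G$,
$$I(G;O''\mid O)\le I(G;O'\mid O)+I(G;O''\mid O,O')\le I(G;O'\mid O)+I(G;O''\mid O').$$
Put $L=\gamma^{-1/2}$, $W=X_L$ and $W'=Y_L$. Let $\alpha_w$ be the law of $tX$ given $W=w$, and let $\alpha'_{w'}$ be the law of $-\tb Y$ given $W'=w'$. As $L\ge\max\{t^{-2},\tb^{-2}\}$, the hypothesis gives $\tr J(W),\tr J(W')\le\gamma n$.

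\smallskip\noindent\emph{Step 1: one link.} Suppose $W,W'$ are coupled so that
\begin{equation}\label{eq:link}
H(tW+\tb W')\ge tH(W)+\tb H(W')-\eta n,\qquad\text{where }\eta\ge1/L .
\end{equation}
We show that $\EE\Delta(\alpha_W,\alpha'_{W'})\le C\eta n$.

Given $(W,W')$, sample $X$ and $Y$ independently from their windows. Put $N=W-X$ and $N'=W'-Y$. Then $\|\EE[N\mid W]\|^2=L^2\tr J(W)\le n$, and likewise for $N'$. Hence $|\EE\ip N{N'}|\le n$, and
$$\|aN+a'N'\|^2\le(a^2+a'^2)(L+1)n\qquad\text{for all }a,a'\in\R.$$
Write $H_0=\frac n2\log(2\pi eL)$, $c=t^2+\tb^2$ and $S=tX+\tb Y$. We have $H(S)\le\log V+\delta n$ and $H(X\mid W)=\log V+H_0-H(W)$. Therefore
\begin{align*}
H(S\mid W,W')&\le H(S\mid tW+\tb W')\le H(S)+H(tN+\tb N')-H(tW+\tb W')\\
&\le tH(X\mid W)+\tb H(Y\mid W')+\frac n2\log c+C\eta n .
\end{align*}
The linear map taking $(O_1,O_2)$ to $\big(S,(\tb^2O_1+t^2O_2)/c\big)$ preserves volume. Given the windows, its second component is a translate of $G+t\tb(tN'-\tb N)/c$. So
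$$H(O_1,O_2\mid W,W')\le tH(X\mid W)+\tb H(Y\mid W')+H_0+n\log(t\tb)+C\eta n .$$
On the other hand, $H(W)-H(X+G/t)\le L\gamma n/2$ and $H(W\mid X+G/t)\ge H_0$. Thus $H(O_1\mid W)\ge H_0+n\log t-\eta n$. With $\omega=H(X\mid W)-H(Y\mid W')$, we obtain
$$I(G;O_2\mid O_1,W,W')=H(O_1,O_2\mid W,W')-H(O_1\mid W)-H(\tb Y\mid W')\le t\omega+C\eta n .$$
Symmetrically, $I(G;O_1\mid O_2,W,W')\le-\tb\omega+C\eta n$. Both informations are nonnegative, so both are at most $C\eta n$.

\smallskip\noindent\emph{Step 2: a chain of links.} Let $m$ be an odd integer comparable to $\gamma^{-1/4}$, and let $\theta=\pi/(2m)$. For independent standard Gaussian vectors $Z,Z'$, put $Z_j=\cos(j\theta)Z+\sin(j\theta)Z'$. Let $T,T'$ be the Brenier maps from the standard Gaussian to the laws of $W,W'$. Put $W_j=T(Z_j)$ for even $j$ and $W_j=T'(Z_j)$ for odd $j$. Then $W_0$ and $W_m$ are independent.

Consecutive vectors $Z_j,Z_{j+1}$ have the form $\cos(\theta/2)\zeta\mp\sin(\theta/2)\zeta'$, with $\zeta,\zeta'$ independent and standard. Given $\zeta'$, both $W_j$ and $W_{j+1}$ are gradients of convex functions of $\zeta$. Also
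$$I(W_j;\zeta'),\ I(W_{j+1};\zeta')\le-n\log\cos(\theta/2)\le\theta^2n.$$
Applying \eqref{eq:mccann} conditionally on $\zeta'$, we see that each consecutive pair satisfies \eqref{eq:link} with $\eta=C\sqrt\gamma$. By Step 1 and the triangle inequality,
$$\EE\Delta(\alpha_{W_0},\alpha'_{W_m})\le Cm\sqrt\gamma\,n\le C\gamma^{1/4}n .$$

\smallskip\noindent\emph{Step 3: removing the windows.} Now take $W,W'$ independent. They are independent of $G$, so $I(G;O_1,O_2)\le I(G;O_1,O_2\mid W,W')$. Moreover,
$$I(G;O_1\mid W)=F_1+H(W\mid X+G/t)-H(W\mid X)\le F_1+Cn/L,$$
and similarly for $O_2$. Since $\dd=2I(G;O_1,O_2)-F_1-F_2$, we conclude that $\dd\le\EE\Delta(\alpha_W,\alpha'_{W'})+Cn/L$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{monotone}]
Under the Brenier coupling of $X_s$ and $Y_s$, Lemma \ref{match} shows that the means of the two windows are $o(\sqrt n)$ apart. Hence so are the two scores, which gives the second claim.

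For the first, fix $R>s$ and let $W=X_R$. By Theorem \ref{local} there is a vector $Z$ with $\|X-Z\|=o(\sqrt n)$ whose law given $W$ is log-concave. For $U=X$ or $U=Z$, put
$$q_\tau(U)=\big\|\Pi\,\EE[G\mid U+\sqrt\tau G,W]\big\|^2=\max_\varphi\big(2\EE\ip{\Pi G}\varphi-\|\Pi\varphi\|^2\big),$$
where $\varphi$ ranges over functions of $(U+\sqrt\tau G,W)$. Suppose $\varphi$ has a bounded Lipschitz constant in its first argument and $\|\varphi\|=O(\sqrt n)$. Then exchanging $X$ and $Z$ changes the last expression by $o(n)$.

Taking $\varphi=\sqrt\sigma\,\Phi_\sigma$ gives $q_\sigma(Z)\ge\tr\Pi\Gamma_\sigma-o(n)$. Let $e^{-\psi_\tau}$ be the conditional density of $Z+\sqrt\tau G$ given $W$. The optimal $\varphi$ for $Z$ is $\sqrt\tau\,\nabla\psi_\tau$, which is $\tau^{-1/2}$-Lipschitz. So $q_\tau(X)\ge q_\tau(Z)-o(n)$.

The Fisher matrix of $e^{-\psi_\tau}$ is $\EE\nabla^2\psi_\tau$, and its derivative in $\tau$ is $-\EE(\nabla^2\psi_\tau)^2$. As $0\le\nabla^2\psi_\tau\le\Id/\tau$, the product of $\tau$ and this Fisher matrix is nondecreasing. Hence so is $q_\tau(Z)$.

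Now choose $\tau>s$ with $1/\tau+1/R=1/s$. Observing $(X+\sqrt\tau G,W)$ is equivalent to observing $X+\sqrt sG'$ together with an independent Gaussian vector $G''$, where $G=\sqrt{s/\tau}\,G'+\sqrt{s/R}\,G''$. Therefore
$$\tr\Pi\Gamma_s+sn/R\ge q_\tau(X)\ge q_\sigma(Z)-o(n)\ge\tr\Pi\Gamma_\sigma-o(n).$$
Since $R$ is arbitrary, the lemma follows.
\end{proof}

\section{Intermediate results, Part III: one convex body}\label{s:III}

\subsection{Setup}

We now prove Proposition \ref{extract}. By (R2), we can choose an integer $R\ge1/\eps$ with $\sup\lambda-\lambda(R)<\eps$. Put $\eta=\eps^2/R$. By \eqref{eq:mmse},
$$\|X-\EE[X\mid X_s]\|^2\le4s\big(H(X\mid X_{2s})-H(X\mid X_s)\big).$$
So (R2) also provides an integer $R'>R$ such that, for all late terms,
\begin{equation}\label{eq:sparse}
\|X_R-\EE[X_R\mid X_{R'}]\|,\ \|Y_R-\EE[Y_R\mid Y_{R'}]\|\le\eta\sqrt{(R'-R)n}.
\end{equation}
Given $L$, put $L_1=2L+8\sqrt{R'}$, and let $\mathcal B_w$ be the ball of radius $L_1\sqrt n$ around $w$. Abbreviate $\mu_x=\mu_{R,x}$ and $\mu'_y=\mu'_{R,y}$. Define
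$$\ell_s(x)=\log(Vf_s(x))+\frac n2\log(2\pi es).$$
This measures the logarithm of the volume of $A$ seen by a window, because
\begin{equation}\label{eq:density}
\mu_{s,x}(a)=\mathbf 1_A(x+a)\exp\Big(-\ell_s(x)+\frac n2-\frac{|a|^2}{2s}\Big).
\end{equation}

\subsection{Lemmas}

\begin{lem}\label{independent}
For late terms there is a coupling of $\mathbf X=(X_R,X_{R'})$ and $\mathbf Y=(Y_R,Y_{R'})$ in which $X_{R'}$ is independent of $\mathbf Y$, the vector $Y_{R'}$ is independent of $\mathbf X$, and $\EE\,\cW^2(\mu_{X_R},\mu'_{Y_R})\le C\eps^2n$.
\end{lem}

\begin{lem}\label{typical}
For late terms, the pair $(x,w)=(X_R,X_{R'})$ has the following properties with probability at least $0.99$:
\begin{enumerate}[(G1)]
\item $|x-w|\le2\sqrt{R'n}$;
\item $\mu_x\{a:(1-\eps)Rn\le|a|^2\le4Rn\}\ge3/4$;
\item $H(\mu_x*\phi_1)\le\ell_R(x)+C\eps n$;
\item $\log|A\cap\mathcal B_w|\le\ell_R(x)+C\eps n$.
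\end{enumerate}
\end{lem}

\subsection{Proof of Proposition \ref{extract}}

Take the coupling of Lemma \ref{independent}, and let $\mathbf Y^*$ be a copy of $\mathbf Y$ that is conditionally independent of it given $\mathbf X$. Then each of $X_{R'}$ and $Y_{R'}$ is independent of $\mathbf Y^*$. By Theorem \ref{local} there is a log-concave measure $\nu$, depending only on $\mathbf Y^*$, with $\EE\,\cW^2(\mu'_{Y^*_R},\nu)=o(n)$.

Call $(x,w)$ \emph{good} if it satisfies (G1)--(G4) and $\cW(\mu_x,\nu)\le C\eps\sqrt n$. Define good values of $\mathbf Y$ in the same way. For a suitable $C$, the triangle inequality and Markov's inequality show that $\mathbf X$ and $\mathbf Y$ are both good with probability at least $0.9$. Fix a value of $\mathbf Y^*$ for which this holds conditionally. This fixes $\nu$, and does not change the laws of $X_{R'}$ and $Y_{R'}$. So there is a set $\Omega$ with $\mathbb P(X_{R'}\in\Omega)\ge0.9$ such that every $w\in\Omega$ belongs to a good pair $(x(w),w)$. The same holds for $Y$, with the same $\nu$.

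Write $\nu*\phi_1=e^{-\psi}$ and $H_*=H(\nu*\phi_1)$. Let $(x,w)$ be good, and couple $a\sim\mu_x$ optimally with $Z\sim\nu$. We have $0\le\nabla^2\psi\le\Id$, $\|\nabla\psi(Z+G)\|^2\le n$ and $\Var\psi(Z+G)\le n$. So for large $n$,
\begin{equation}\label{eq:psi}
\EE|\psi(a+G)-H_*|\le\sqrt n\,\|a-Z\|+\tfrac12\|a-Z\|^2+\sqrt n\le C\eps n .
\end{equation}
Since $\psi(a)\le\EE[\psi(a+G)\mid a]$, there is $C_1=C_1(t)$ such that $\psi(a)\le H_*+C_1\eps n$ with probability at least $3/4$. Define
$$K=\{\psi\le H_*+C_1\eps n\}\cap\{|a|\le2\sqrt{Rn}\}.$$
This is a compact convex set that depends only on $\nu$, and $|K|\le e^{H_*+C_1\eps n}$.

We have $D(\mu_x*\phi_1\|\nu*\phi_1)\le\frac12\|a-Z\|^2$, so \eqref{eq:psi} and (G3) give
$$H_*\le H(\mu_x*\phi_1)+C\eps n\le\ell_R(x)+C\eps n.$$
By (G2), the set $K\cap\{|a|^2\ge(1-\eps)Rn\}$ has $\mu_x$-measure at least $1/2$. By \eqref{eq:density} this implies $|A\cap(x+K)|\ge\frac12e^{\ell_R(x)-\eps n/2}$. Together with (G4), we obtain
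\begin{equation}\label{eq:piece}
|A\cap(x+K)|\ge e^{-C\eps n}\max\{|K|,\,|A\cap\mathcal B_w|\}.
\end{equation}

Take a maximal $\frac12L_1\sqrt n$-separated set $\Omega_0\subset\Omega$, and let $P=\{x(w):w\in\Omega_0\}$. By (G1), $P$ is $L\sqrt n$-separated. So the sets $p+K$ are disjoint, and $P$ is finite because each of them meets $A$. The balls $\mathcal B_w$, $w\in\Omega_0$, cover the $\frac12L_1\sqrt n$-neighbourhood of $\Omega$. This neighbourhood contains $X$ with probability at least $1/2$. Summing \eqref{eq:piece} over $\Omega_0$ gives $|A\cap(P+K)|\ge e^{-C\eps n}V$. The same argument, with the same $K$, produces $Q$. \qed

\subsection{Proofs of Lemmas}

\begin{proof}[Proof of Lemma \ref{independent}]
Take $X_{R'}$ and $Y_{R'}$ independent. Given them, couple the conditional laws of $X_R$ and $Y_R$ by the Brenier map. This gives the stated independence. Let $S=tX_R+\tb Y_R$. By \eqref{eq:mccann},
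$$H(S\mid X_{R'},Y_{R'})\ge tH(X_R\mid X_{R'})+\tb H(Y_R\mid Y_{R'}).$$
The pair $(S,Y_{R'})$ determines $S/t-(\tb/t)\EE[Y_R\mid Y_{R'}]$. By \eqref{eq:sparse}, this vector is within $(1+C\eta)\sqrt{(R'-R)n}$ of $X_{R'}$ in the norm $\|\cdot\|$. Hence
$$I(S;X_{R'}\mid Y_{R'})=H(X_{R'})-H(X_{R'}\mid S,Y_{R'})\ge I(X_R;X_{R'})-C\eta n .$$
It follows that
$$H(S)\ge H(S\mid Y_{R'})\ge H(S\mid X_{R'},Y_{R'})+I(X_R;X_{R'})-C\eta n.$$
The same holds with $I(Y_R;Y_{R'})$ in place of $I(X_R;X_{R'})$. Averaging the two bounds with weights $t,\tb$ gives $H(S)\ge tH(X_R)+\tb H(Y_R)-C\eta n$. By Lemma \ref{match}, the mean of $\cW^2$ is at most $CR(\eta+\delta)n\le C\eps^2n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{typical}]
Properties (G1) and (G2) hold with probability tending to $1$, because the norm of a Gaussian vector concentrates.

The variable $H(\mu_x*\phi_1)-H(\mu_x)$ is nonnegative. By (R1), its mean is
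$$H(X+G)-H(X)+H(X_R\mid X+G)-H(X_R\mid X)\le\eps n+\frac n{2R}\le2\eps n .$$
By \eqref{eq:density}, $\EE|H(\mu_x)-\ell_R(x)|\le\sqrt n$. Markov's inequality gives (G3).

For (G4), fix an integer $R''\ge L_1^2/\eps^2$. With probability tending to $1$ we have $|X_{R''}-w|\le\sqrt{R''n}$. In that case $\mathcal B_w$ lies within $(1+\eps)\sqrt{R''n}$ of $X_{R''}$, so
$$\ell_{R''}(X_{R''})\ge\log|A\cap\mathcal B_w|-2\eps n .$$
Let $p_s=\mu_{s,X_s}(X-X_s)$. By \eqref{eq:density}, $\ell_{R''}(X_{R''})-\ell_R(X_R)$ differs from $\log(p_R/p_{R''})$ by $O(\sqrt n)$ in $L^1$. The mean of this logarithm is $H(X\mid X_{R''})-H(X\mid X_R)$, which is at most $\eps n$ for late terms. Its negative part has mean at most $1$, since $\EE[p_{R''}/p_R]\le1$ by the Markov property. Markov's inequality now gives (G4).
\end{proof}

\section{Putting it all together}\label{s:final}

\begin{proof}[Proof of Theorem \ref{main}]
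Suppose the theorem fails for some $t$ and $\eps_0$. Then there is a tight sequence of counterexamples. In bounded dimension, \eqref{eq:FHT} gives the conclusion with $P$ and $Q$ single points. So $n\to\infty$.

Let $\eps$ be small in terms of $t$ and $\eps_0$. The conclusion is invariant under linear maps, so by Proposition \ref{position} we may assume that the sequence is $\eps$-regular. Apply Proposition \ref{extract} with $L=5\sqrt R/\eps_0$. Then (i) and (iii) hold. The sets $p+K$ are disjoint and $A$ has density at least $e^{-C\eps n}$ in each, so $|P+K|\le e^{C\eps n}V$. The same holds for $Q$, which proves (ii).

For $z\in tP+\tb Q$, the Brunn--Minkowski inequality gives $|(tA+\tb B)\cap(z+K)|\ge e^{-C\eps n}|K|$. So a maximal family of disjoint sets $z+K$ with $z\in tP+\tb Q$ has at most
$$e^{(C\eps+\delta)n}V/|K|\le e^{C\eps n}\min\{\#P,\#Q\}$$
members. By maximality, the corresponding sets $z+K-K$ cover $tP+\tb Q$. This proves (iv), and contradicts the choice of the sequence.
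\end{proof}

\begin{proof}[Proof of Theorem \ref{cubes}]
As before, suppose there is a tight sequence of counterexamples with $n\to\infty$, and let $\eps$ be small. Since $A$ is a union of unit cubes, extending it in one coordinate at a time gives $|A+[-\eps/2,\eps/2]^n|\le(1+\eps)^nV$. Choose $\sigma=\sigma(\eps)$ so small that the point of $\eps\mathbb Z^n$ nearest to $\sigma G$ has Shannon entropy at most $\eps n$. Conditioning on this point gives $H(X+\sigma G)\le H(X)+2\eps n$, and similarly for $Y$.

Dilate both sets by $1/\sigma$. Then (R1) holds with $2\eps$. Moreover,
$$H(X\mid X_R)-H(X\mid X_1)\le I(X;X_1)\le\frac{nM^2}{2\sigma^2}\qquad\text{for all }R,$$
and similarly for $Y$. So a subsequence is $2\eps$-regular. Apply Proposition \ref{extract} with $L>4\sqrt R+M/\sigma$. Every point of $P$ is within $2\sqrt{Rn}$ of $A$, whose diameter is at most $M\sqrt n/\sigma$. Hence $P$ is a single point, and so is $Q$. For small $\eps$ this is a contradiction.
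\end{proof}

\section{Open Problems}

Our proof gives no rate. By analogy with \eqref{eq:FHT}, and with the convex case \cite{LLSY}, we expect a square root.

\begin{conj}
Theorem \ref{main} holds with $\delta=c_t\eps^2$ for some $c_t>0$.
\end{conj}

Conclusion (iv) controls $tP+\tb Q$ only at the resolution of $K$. An exact version would make Theorem \ref{main} a converse to the second example of the introduction.

\begin{conj}
In Theorem \ref{main} one can take $P=Q$, contained in a subspace of dimension at most $\eps n$, with $\#(tP+\tb P)\le(1+\eps)^n\#P$.
\end{conj}

\end{document}
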